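\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\Hy}{\mathcal{H}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\symp}[1]{\mathrm{Sp}(6,#1)}
\newcommand{\res}{\operatorname{res}}

\begin{document}

\title[Picard numbers of moduli spaces]
{Unbounded Picard numbers of moduli spaces of genus three curves with level structure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Picard numbers of the finite \'etale covers of the moduli stack of genus three curves are unbounded. In particular, the genus three mapping class group has finite index subgroups with arbitrarily large second Betti number. The classes come from the components of the hyperelliptic locus: on the covers whose groups contain the Johnson kernel, these components satisfy only boundedly many linear relations. For an explicit infinite family of covers we show that the only relations are the $35$ which already hold at level two.
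\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This note concerns the divisors on moduli spaces of curves of genus $3$ with a level structure which need not be abelian. Such a space is the quotient $\M(G)$ of Teichm\"uller space by a finite index subgroup $G$ of the mapping class group. We ask how many independent divisor classes it can carry.

There are many results saying that level structures are invisible in low degrees. Hain \cite{hain} proved that $H^1(\M_g[n])=0$ for $g\geq 3$, and Putman \cite{putmanab} extended this to all finite index subgroups containing the Johnson kernel. Putman \cite{putman} also proved that $H^2(\M_g[n])$ is one dimensional for $g\geq 5$. In genus $3$, Gaifullin \cite{gaifullin} recently showed that the second homology of the Torelli group is finitely generated. Together with the low degree cohomology of congruence subgroups of $\symp{\Z}$, this bounds the second Betti number of $\M_3[n]$ independently of $n$. At level $2$ one can see what happens to the obvious divisors. The hyperelliptic locus in $\M_3[2]$ has $36$ components, but the first cohomology of its complement is the $35$ dimensional representation $\phi_{35b}$ of $\symp{\mathbb{F}_2}$, see Bergvall \cite{bergvall}. Thus the $36$ components span only a line.

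We show that the situation changes as soon as the level structure sees the Johnson homomorphism. The hyperelliptic locus then breaks into arbitrarily many components, while the number of relations between them stays bounded (Theorem~\ref{boundedthm}). For each $n$ prime to $6$ we obtain a Galois cover $\M(G_n)\to\M_3[2n]$ of degree $n^{14}$ on which the hyperelliptic locus has $36n^{14}$ components, and these span a subspace of dimension exactly
\begin{equation*}
 36n^{14}-35
\end{equation*}
in $H^2$ (Theorem~\ref{explicitthm}). Hence Picard numbers are unbounded in the tower of finite covers of $\M_3$, and Putman's theorem on $H^1$ has no analogue for $H^2$ in genus $3$.

The paper is organized as follows. Section~\ref{backgroundsec} recalls the Johnson homomorphism and defines the groups $G_n$. In Section~\ref{markedsec} we prove that Weierstrass points on cyclic covers of genus $2$ curves give independent divisor classes. The heart of the paper is Section~\ref{hypsec}, where we transfer this to genus $3$ by attaching an elliptic tail. In Section~\ref{modulisec} we deduce the results on Picard numbers, and Section~\ref{quarticsec} gives the consequences for plane quartics.

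\section{Background}
\label{backgroundsec}

All varieties are complex and all cohomology has complex coefficients.

\subsection{Level structures}
Let $S$ be a closed oriented surface of genus $3$, let $\Gamma$ be its mapping class group and let $\T$ be its Teichm\"uller space. For a subgroup $G\subset\Gamma$ of finite index, $\M(G)=G\backslash\T$ is a quasi-projective variety with $H^*(\M(G))=H^*(G)$. If $G$ is torsion free, then $\M(G)$ is smooth, and it is finite and \'etale over the moduli stack. The \emph{Picard number} $\rho(G)$ is the dimension of the subspace of $H^2(\M(G))$ spanned by divisors.

Put $V=H_1(S,\Z)$. The kernel $\Gamma[n]$ of the action on $V/nV$ gives the usual space $\M_3[n]$, and it is torsion free for $n\geq 3$. The kernel of the action on $V$ is the \emph{Torelli group} $\I$. We write $T_a$ for the Dehn twist about a curve $a$ and refer to \cite{farbmargalit} for standard facts on mapping class groups.

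\subsection{The Johnson homomorphism}
Let $\omega\in\wedge^2V$ be the symplectic element and put
\begin{equation*}
 U=\wedge^3V/(\omega\wedge V).
\end{equation*}
This is a free abelian group of rank $14$. Johnson \cite{johnson} constructed a surjective homomorphism $\tau:\I\to U$ such that $\tau(\gamma\delta\gamma^{-1})=\gamma\tau(\delta)$ for all $\gamma\in\Gamma$. Its kernel $\K$ is the \emph{Johnson kernel}. It contains the twists about all separating curves.

An essential separating curve $s$ cuts $S$ into a piece $S_1$ of genus $1$ and a piece $S_2$ of genus $2$. Collapsing the boundary of $S_2$ gives a closed surface $\Sigma$ of genus $2$ with a marked point. The stabilizer $\Gamma_s$ of $s$ satisfies
\begin{equation*}
 \Gamma_s/\langle T_s\rangle=\Gamma_{1,1}\times\Gamma_{2,1},
\end{equation*}
where $\Gamma_{g,1}$ is the mapping class group in genus $g$ with one marked point. The second factor contains the point pushing subgroup $\pi=\pi_1(\Sigma)$. Any lift $\tilde\gamma\in\Gamma_s$ of an element $\gamma\in\pi$ lies in $\I$, and Johnson's formula for bounding pair maps gives
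\begin{equation}
\label{pusheq}
 \tau(\tilde\gamma)=\pm\,\omega_s\wedge[\gamma].
\end{equation}
Here $\omega_s$ is the symplectic element of $H_1(S_1,\Z)$ and the sign does not depend on $\gamma$. We write $U_s\subset U$ for the image of $\omega_s\wedge H_1(S_2,\Z)$.

\subsection{Curves of genus three}
Let $\J\subset\Gamma$ be the conjugacy class of hyperelliptic involutions. The fixed locus $\T^j$ of $j\in\J$ is a smooth connected hypersurface in $\T$. A curve has at most one hyperelliptic involution, so the hyperelliptic locus in $\T$ is the disjoint union
\begin{equation*}
 \Hy=\coprod_{j\in\J}\T^j .
\end{equation*}
The components of its image $\Hy(G)\subset\M(G)$ correspond to the $G$-orbits in $\J$. We denote their number by $h(G)$. The complement $\Q(G)=\M(G)\setminus\Hy(G)$ is the \emph{quartic locus}.

\begin{thm}[A'Campo \cite{acampo}]
\label{acampothm}
The image in $\symp{\Z}$ of the centralizer of a hyperelliptic involution is the preimage of a subgroup $S_8\subset\symp{\mathbb{F}_2}$ of index $36$.
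\end{thm}

In particular, $\I$ and $\Gamma[2]$ have the same $36$ orbits in $\J$.

Fix $j_0\in\J$. It acts as $-1$ on $V$ and hence on $U$. For $\gamma\in\Gamma$ we may therefore define
\begin{equation*}
 k(\gamma)=\tau(\gamma j_0\gamma^{-1}j_0)\in U.
\end{equation*}
The equivariance of $\tau$ shows that $k(\gamma\delta)=k(\gamma)+\gamma k(\delta)$ and that $k=2\tau$ on $\I$. This is a form of Morita's extension of the Johnson homomorphism \cite{morita}. For odd $n$ we obtain a homomorphism
\begin{equation}
\label{leveleq}
 \Gamma\to(U/nU)\rtimes\symp{\Z/2n\Z},\qquad\gamma\mapsto(k(\gamma),\gamma).
\end{equation}
It is surjective because $2$ is invertible modulo $n$. We let $G_n$ be its kernel. Thus $G_1=\Gamma[2]$, the group $G_n$ has index $n^{14}$ in $\Gamma[2n]$, and $G_n\cap\I=\tau^{-1}(nU)$. These are nilpotent level structures of the kind studied by Pikaart and de Jong \cite{pikaartdejong}.

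\begin{lem}
\label{countlem}
For odd $n$, the group $\Gamma/G_n$ permutes the components of $\Hy(G_n)$ transitively, with stabilizer $S_8\times\symp{\Z/n\Z}$. In particular, $h(G_n)=36n^{14}$.
\end{lem}

\begin{proof}
The stabilizer of the component given by $j_0$ is the image under \eqref{leveleq} of the centralizer of $j_0$. The map $k$ vanishes on this centralizer, so the claim follows from Theorem~\ref{acampothm}.
\end{proof}

\section{Curves of genus two with marked points}
\label{markedsec}

\subsection{Cyclic covers}
Give $\Sigma$ a hyperbolic metric. Let $\iota$ be its hyperelliptic involution and let $W$ be the set of its six Weierstrass points. Every simple closed geodesic is preserved by $\iota$, and a nonseparating one passes through exactly two points of $W$, see \cite{haassusskind}. These two points depend only on the homology class of the geodesic modulo $2$.

Let $\chi:H_1(\Sigma,\Z)\to\C^*$ be a character of finite order $m$ and let $\hat\Sigma\to\Sigma$ be the corresponding cyclic cover. We regard $\chi$ as a faithful character of the deck group. Let $\hat\Sigma^\circ$ be the complement of the preimage of $W$. If $c\in H^1(\hat\Sigma^\circ)$ and $w$ lies over $W$, the \emph{residue} $\res_wc$ is the value of $c$ on a small positive loop around $w$.

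By a \emph{band} we mean a closed $\iota$-invariant annulus $A\subset\Sigma$ whose core $a$ is nonseparating and satisfies $\chi(a)=1$. A band contains two points of $W$, and $\iota$ exchanges its boundary circles. Its preimage in $\hat\Sigma$ consists of $m$ copies of $A$. We write $\hat T_A$ for the product of the Dehn twists about their $2m$ boundary circles, and we define
\begin{equation*}
 N_\chi=\left\{c\in H^1(\hat\Sigma^\circ)\ \middle|\
 \begin{array}{l}
 g^*c=\chi(g)c\text{ for all deck transformations }g,\\
 \hat T_A^*c=c\text{ for all bands }A
 \end{array}\right\}.
\end{equation*}
Testing classes on a cover against lifted Dehn twists is a familiar device, see for instance Looijenga \cite{looijenga} and Putman and Wieland \cite{putmanwieland}. We shall use it to control residues.

For $c\in N_\chi$ and a lift $\hat A$ of a band, let $e(\hat A)$ be the sum of the two residues of $c$ in $\hat A$. We call a band with core $a$ \emph{good} if $\chi$ is nontrivial on $a^\perp$, that is, on the loops in $\Sigma\setminus a$.

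\begin{lem}
\label{pantslem}
Let $c\in N_\chi$ and let $A_1,A_2,A_3$ be disjoint good bands whose complement consists of two pairs of pants. If $\hat A_1,\hat A_2,\hat A_3$ are the lifts adjacent to a lift of one of the pairs of pants, then
\begin{equation*}
 e(\hat A_1)+e(\hat A_2)+e(\hat A_3)=0.
\end{equation*}
\end{lem}

\begin{proof}
Let $\hat A$ be a lift of a good band $A$. Orient its core $\hat a$ and its boundary circles $\hat a'$ and $\hat a''$ in parallel. For a cycle $z$ in $\hat\Sigma^\circ$, the Picard--Lefschetz formula and the two conditions defining $N_\chi$ give
\begin{equation*}
 0=c(\hat T_Az-z)=\pm\bigl(c(\hat a')+c(\hat a'')\bigr)\,\Bigl\langle z,\sum_g\chi(g)\,g\hat a\Bigr\rangle ,
\end{equation*}
where $g$ runs over the deck group.

The class $\sum_g\chi(g)\,g\hat a$ is nonzero in $H_1(\hat\Sigma,\C)$. Otherwise it would be the boundary of a linear combination of the components of $\hat\Sigma\setminus\bigcup_gg\hat a$. After averaging, the coefficients would transform by $\chi$ under the deck group. As $A$ is good, $\chi$ is nontrivial on the stabilizer of each component. So all coefficients would vanish, which is absurd.

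Since $H_1(\hat\Sigma^\circ)$ maps onto $H_1(\hat\Sigma)$, we conclude that $c(\hat a')+c(\hat a'')=0$. Thus $c$ takes the same value on the two boundary circles of $\hat A$ when these have the boundary orientation. The sum of the two values is $e(\hat A)$, so each equals $e(\hat A)/2$.

The character $\chi$ is trivial on the two pairs of pants, so they lift homeomorphically. They contain no points of $W$. Hence $c$ vanishes on the boundary of each lift, and the lemma follows.
\end{proof}

\begin{prop}
\label{residueprop}
If $m\geq4$, then all residues of all classes in $N_\chi$ vanish.
\end{prop}

\begin{proof}
Let $\zeta$ be a primitive $m$th root of unity. Choose simple closed geodesics $u_1,v_1,u_2,v_2$ forming a geometric symplectic basis with
\begin{equation*}
 \chi(u_1)=\chi(v_1)=\chi(u_2)=1,\qquad\chi(v_2)=\zeta.
\end{equation*}
Number the Weierstrass points so that
\begin{equation*}
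 w_1,w_2\in u_1,\qquad w_2,w_3\in v_1,\qquad w_4,w_5\in v_2,\qquad w_5,w_6\in u_2.
\end{equation*}
Let $c\in N_\chi$. If its residue vanishes at one lift of $w_i$, then it vanishes at all of them. We proceed in three steps.

(\emph{i}) Let $a_1=u_1$ and let $a_2$ be a simple closed geodesic of class $u_2-2u_1$ disjoint from $a_1$. It passes through $w_5$ and $w_6$. The classes $b_1=v_1+2v_2$ and $b_2=v_2$ are dual to $a_1$ and $a_2$, and
\begin{equation*}
 \chi(b_1)=\zeta^2,\qquad\chi(b_2)=\zeta.
\end{equation*}
Removing thin bands around $a_1$ and $a_2$ leaves a sphere $X$ with four holes, which contains $w_3$ and $w_4$. Choose simple closed geodesics $a_+$ and $a_-$ in $X$ of classes $a_1+a_2$ and $a_1-a_2$. Both pass through $w_3$ and $w_4$. The classes $b_2$, $b_1$, $b_1-b_2$ and $b_1+b_2$ are orthogonal to $a_1$, $a_2$, $a_+$ and $a_-$ respectively, and $\chi$ takes the values $\zeta$, $\zeta^2$, $\zeta$ and $\zeta^3$ on them. Since $m\geq 4$, thin bands around all four geodesics are good.

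Let $\hat X$ be a lift of $X$, and let $e_0$ be the sum of the two residues of $c$ in $\hat X$. It is adjacent to two lifts $\hat A,\hat A'$ of the band around $a_1$ and to two lifts $\hat B,\hat B'$ of the band around $a_2$, and
\begin{equation*}
 e(\hat A')=\zeta^{\pm2}e(\hat A),\qquad e(\hat B')=\zeta^{\pm1}e(\hat B).
\end{equation*}
The lift to $\hat X$ of one of $a_+,a_-$ separates $\hat A,\hat B$ from $\hat A',\hat B'$. The lift of the other separates $\hat A,\hat B'$ from $\hat A',\hat B$. Lemma~\ref{pantslem} therefore gives
\begin{equation*}
 e(\hat A)+e(\hat B)=e(\hat A')+e(\hat B)=e(\hat A)+e(\hat B')=-e_0 .
\end{equation*}
It follows that
\begin{equation}
\label{threeeq}
 e(\hat A)=e(\hat B)=e_0=0.
\end{equation}

(\emph{ii}) Let $Z$ be the one-holed torus with geodesic boundary which contains $u_1$ and $v_1$. It lifts homeomorphically to $\hat\Sigma$. Let $r_1,r_2,r_3$ be the residues of $c$ over $w_1,w_2,w_3$ in one lift. The equation $e(\hat A)=0$ says that $r_1+r_2=0$. Step (\emph{i}) applies equally well when $(u_1,v_1)$ is replaced by any other symplectic basis of $H_1(Z,\Z)$. Taking $v_1$ and $u_1+v_1$ as the first basis element gives $r_2+r_3=0$ and $r_1+r_3=0$. Thus the residues over $w_1,w_2,w_3$ vanish. Since $e_0=0$, so do those over $w_4$.

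(\emph{iii}) Let $\hat w_5$ and $\hat w_6$ be the two punctures in $\hat B$. By \eqref{threeeq} we have
\begin{equation}
\label{lasteq}
 \res_{\hat w_5}c+\res_{\hat w_6}c=0\qquad\text{for all }c\in N_\chi .
\end{equation}
Identify a thin neighbourhood of $v_2$ with $[-1,1]\times\mathbb{R}/\Z$ in such a way that $\iota(r,\theta)=(-r,-\theta)$. The map $(r,\theta)\mapsto(r,\theta+m(r+1)/2)$, extended by the identity, represents $T_{v_2}^{\pm m}$. It commutes with $\iota$ and preserves $\chi$, so it permutes the bands. The same formula on $[-1,1]\times\mathbb{R}/m\Z$ defines a lift $\varphi$ to $\hat\Sigma$, and $\varphi^*$ preserves $N_\chi$.

The map $\varphi$ fixes $\hat w_6$ and rotates the preimage of $v_2$ by half a turn. If $m$ is odd, then $\varphi(\hat w_5)$ lies over $w_4$. If $m$ is even, then $\varphi(\hat w_5)=g\hat w_5$ with $\chi(g)=-1$. Hence the residue of $\varphi^*c$ at $\hat w_5$ is either $0$ or $-\res_{\hat w_5}c$, while its residue at $\hat w_6$ is that of $c$. In both cases, \eqref{lasteq} applied to $c$ and to $\varphi^*c$ shows that the residues of $c$ at $\hat w_5$ and $\hat w_6$ vanish.
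\end{proof}

\subsection{Weierstrass divisors}
The Teichm\"uller space $\T_{2,1}$ fibres over $\T_2$, and $\pi$ acts on the fibres as on the universal cover of $\Sigma$. Let $\W\subset\T_{2,1}$ be the smooth hypersurface where the marked point is a Weierstrass point. A locally constant complex function on a smooth hypersurface is the same as a divisor with complex coefficients supported on it, and we shall not distinguish between the two.

\begin{prop}
\label{weierprop}
Let $G'\subset\Gamma_{2,1}$ be a torsion free normal subgroup of finite index. Let $\varepsilon:\W\to\C$ be locally constant and $G'$-invariant, and suppose that $\varepsilon(\gamma w)=\chi(\gamma)\varepsilon(w)$ for all $\gamma\in\pi$, where $\chi$ has finite order $m\geq4$. If the class of $\varepsilon$ in $H^2(G'\backslash\T_{2,1})$ vanishes, then $\varepsilon=0$.
\end{prop}

\begin{proof}
After shrinking $G'$ we may assume that $\pi'=G'\cap\pi$ lies in $\ker\chi$ and that the image $G''$ of $G'$ in the genus $2$ mapping class group is torsion free. Then $Y=G'\backslash\T_{2,1}$ is an unramified Galois cover, with group $\pi/\pi'$, of the universal curve over $B=G''\backslash\T_2$. Let $Y^\circ\subset Y$ be the complement of the image of $\W$. It is a fibre bundle over $B$.

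By the Gysin sequence there is a class in $H^1(Y^\circ)$ whose residues are given by $\varepsilon$. Projecting to the $\chi$-eigenspace of $\pi/\pi'$ does not change the residues. The restriction of the projected class to a fibre is invariant under $\ker\chi$. It is therefore the pullback of a unique class $c\in H^1(\hat\Sigma^\circ)$, which satisfies $g^*c=\chi(g)c$ and has residues $\varepsilon$.

Let $A$ be a band with core $a$ and boundary circles $a'$ and $a''$. Choose $d>0$ with $T_a^{2d}\in G''$. The monodromy of the universal curve can be taken to commute with $\iota$. By the theorem of Birman and Hilden \cite{birmanhilden}, the monodromy of $(\Sigma,W)$ along $T_a^{2d}$ is thus isotopic to $(T_{a'}T_{a''})^{\pm d}$. A class restricted from $Y^\circ$ is monodromy invariant, so $c$ is fixed by some lift of this homeomorphism to $\hat\Sigma$. That lift differs from $\hat T_A^{\pm d}$ by a deck transformation, and hence $\hat T_A^{dm}$ fixes $c$. Since $\hat T_A$ acts unipotently on cohomology, it fixes $c$ as well.

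Thus $c\in N_\chi$, and its residues vanish by Proposition~\ref{residueprop}. Every component of $\W$ meets every fibre of $\T_{2,1}\to\T_2$, so $\varepsilon=0$.
\end{proof}

\section{Hyperelliptic curves}
\label{hypsec}

We now return to genus $3$. Let $F$ be the space of functions $f:\J\to\C$ which are invariant under conjugation by some finite index subgroup $G\supset\K$. We may always take $G$ to be normal and contained in $\Gamma[3]$. Viewing $f$ as a locally constant function on $\Hy$, we obtain a divisor on $\M(G)$ and a class $[f]\in H^2(\M(G))$. Pullback along a finite cover is injective on cohomology, so the vanishing of $[f]$ does not depend on $G$. We let
\begin{equation*}
 R=\{f\in F\mid[f]=0\}
\end{equation*}
be the space of \emph{relations}. It is stable under $\Gamma$.

The group $\I/\K=U$ acts on $F$ with finite orbits. Hence $F=\bigoplus_\psi F_\psi$ and $R=\bigoplus_\psi R_\psi$, where $\psi$ runs over the characters of $U$ of finite order and
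\begin{equation*}
 F_\psi=\{f\in F\mid f(\gamma j\gamma^{-1})=\psi(\tau(\gamma))f(j)\text{ for all }\gamma\in\I,\ j\in\J\}.
\end{equation*}
As $\I$ has $36$ orbits in $\J$, we have $\dim F_\psi\leq36$.

\subsection{Curves with an elliptic tail}
Let $s$ be an essential separating curve. Adding to $\langle T_s\rangle\backslash\T$ the stable curves in which $s$ has been pinched gives a complex manifold
\begin{equation*}
 \D=(\langle T_s\rangle\backslash\T)\sqcup\Delta,\qquad\Delta=\T_{1,1}\times\T_{2,1}.
\end{equation*}
Here $\Delta$ is a smooth divisor, $\Gamma_{1,1}\times\Gamma_{2,1}$ acts properly discontinuously, and $\D$ is everywhere locally the universal deformation space of the corresponding stable curve. See \cite{hubbardkoch} or \cite[Chapter XV]{acg}.

Let $\overline{\Hy}$ be the closure in $\D$ of the image of $\Hy$. A point $E\cup_pC$ of $\Delta$ lies in $\overline\Hy$ if and only if the node $p$ is a Weierstrass point of the genus $2$ curve $C$. Near such a point, $\overline\Hy$ is the fixed locus of the hyperelliptic involution of $E\cup_pC$, see \cite[Chapter XI]{acg}. This involution acts as $-1$ on both tangent lines at the node, so it fixes the smoothing parameter. It acts trivially on the deformations of $(E,p)$ and of $C$, and as $-1$ on the direction which moves $p$ along $C$. Consequently $\overline\Hy$ is a smooth hypersurface which meets $\Delta$ transversally in $\T_{1,1}\times\W$.

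\begin{lem}
\label{taillem}
Let $f\in R_\psi$ and suppose that the restriction of $\psi$ to $U_s$ has order at least $4$. Then $f(j)=0$ for every $j\in\J$ which fixes $s$.
\end{lem}

\begin{proof}
Let $G\supset\K$ be a torsion free normal subgroup of finite index fixing $f$. Since $T_s\in\K$, the function $f$ descends to the image of $\Hy$ in $\D$. Since $\overline\Hy$ is smooth, it extends to a locally constant function $\bar f$ on $\overline\Hy$. By \eqref{pusheq} we have $\gamma^*\bar f=\chi(\gamma)\bar f$ for $\gamma\in\pi$, where $\chi$ is a character of order at least $4$.

Choose a torsion free normal subgroup $G'\subset\Gamma_{2,1}$ of finite index whose preimage in $\Gamma_s$ lies in $G$. Then $\bar f$ is a locally finite divisor on the manifold $G'\backslash\D$. Consider the Gysin sequence
\begin{equation*}
 H^0(G'\backslash\Delta)\to H^2(G'\backslash\D)\to H^2(G'\backslash(\D\setminus\Delta)),
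\end{equation*}
which is equivariant for $\pi$. The image of $[\bar f]$ in the last group is the pullback of $[f]=0$. So $[\bar f]$ comes from the first group, on which $\pi$ acts trivially because $\Delta$ is connected. But $\pi$ acts on $[\bar f]$ through $\chi\neq1$. Hence $[\bar f]=0$.

Now restrict to $\{E\}\times(G'\backslash\T_{2,1})$ for some $E\in\T_{1,1}$. By transversality, $[\bar f]$ restricts to the class of $\varepsilon=\bar f|_{\{E\}\times\W}$. Proposition~\ref{weierprop} gives $\varepsilon=0$, so $\bar f$ vanishes on $\overline\Hy\cap\Delta$.

If $j$ fixes $s$, then $s$ can be pinched within $\T^j$. The closure of the image of $\T^j$ in $\D$ therefore meets $\Delta$, and $f(j)=0$.
\end{proof}

\subsection{Relations between the components}
To apply Lemma~\ref{taillem} we need to know that each hyperelliptic involution fixes enough separating curves.

\begin{lem}
\label{generationlem}
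Let $j\in\J$. The subgroups $U_s$, where $s$ runs over the essential separating curves fixed by $j$, generate $U$.
\end{lem}

\begin{proof}
Let $U_j$ be the subgroup they generate. It is stable under the centralizer of $j$. Choose a chain $c_1,\ldots,c_7$ of $j$-invariant curves and a symplectic basis $u_1,v_1,u_2,v_2,u_3,v_3$ of $V$ in which the classes of the chain are
\begin{equation*}
 u_1,\quad v_1,\quad u_1-u_2,\quad v_2,\quad u_2-u_3,\quad v_3,\quad u_3 .
\end{equation*}
The twists $T_{c_i}$ commute with $j$. Write $\omega_i=u_i\wedge v_i$ and let $x_i$ stand for either of $u_i$ and $v_i$. The group $U$ is generated by the elements $\omega_i\wedge x_l$ with $i\neq l$ and the elements $x_1\wedge x_2\wedge x_3$.

The boundaries of regular neighbourhoods of $c_1\cup c_2$ and of $c_6\cup c_7$ are fixed by $j$. Thus $U_j$ contains $\omega_1\wedge x_2$, $\omega_1\wedge x_3$, $\omega_3\wedge x_1$ and $\omega_3\wedge x_2$. In $U$ we have $\omega_2\wedge x_1=-\omega_3\wedge x_1$ and $\omega_2\wedge x_3=-\omega_1\wedge x_3$, so $U_j$ contains all generators of the first kind. It also contains
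\begin{equation*}
 (T_{c_3}-1)(\omega_1\wedge x_3)=\pm\,u_1\wedge u_2\wedge x_3 .
\end{equation*}
Applying $T_{c_2}-1$ replaces $u_1$ by $\pm v_1$, and applying $T_{c_4}-1$ replaces $u_2$ by $\pm v_2$. This gives all generators of the second kind.
\end{proof}

\begin{thm}
\label{relationthm}
If $\psi^6\neq1$, then $R_\psi=0$. For the trivial character we have $R_1\cong\phi_{35b}$.
\end{thm}

\begin{proof}
Suppose that $\psi^6\neq1$, and let $f\in R_\psi$ and $j\in\J$. By Lemma~\ref{generationlem} there is a separating curve $s$ fixed by $j$ such that $\psi^6$ is nontrivial on $U_s$. The restriction of $\psi$ to $U_s$ then has order at least $4$, so $f(j)=0$ by Lemma~\ref{taillem}.

By Theorem~\ref{acampothm}, the space $F_1$ consists of the $\Gamma[2]$-invariant functions. Since $H^1(\M_3[2])=0$ by \cite{hain}, the Gysin sequence identifies $R_1$ with the first cohomology group of the quartic locus $\Q[2]=\Q(\Gamma[2])$. This group is $\phi_{35b}$, see \cite{bergvall}.
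\end{proof}

\section{The moduli spaces $\M(G)$}
\label{modulisec}

For a finite index subgroup $G\supset\K$, the linear relations in $H^2(\M(G))$ between the components of $\Hy(G)$ form a space isomorphic to $R^G$. If $G$ has torsion, one sees this by pulling back to a torsion free normal subgroup.

\begin{thm}
\label{boundedthm}
Let $G\subset\Gamma$ be a finite index subgroup containing the Johnson kernel. Then
\begin{equation*}
 \dim H^2(\M(G))\geq\rho(G)\geq h(G)-6^{16}.
\end{equation*}
\end{thm}

\begin{proof}
There are $6^{14}$ characters of $U$ with $\psi^6=1$, and $\dim R_\psi\leq36$ for each of them. Theorem~\ref{relationthm} thus gives $\dim R\leq6^{16}$.
\end{proof}

\begin{thm}
\label{explicitthm}
Let $n$ be prime to $6$. The components of the hyperelliptic locus span a subspace of $H^2(\M(G_n))$ of dimension $36n^{14}-35$. As a representation of $\Gamma/G_n=(U/nU)\rtimes\symp{\Z/2n\Z}$, this subspace is
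\begin{equation*}
 \left(\mathrm{Ind}_{S_8\times\symp{\Z/n\Z}}^{\Gamma/G_n}\C\right)\Big/\,\phi_{35b}.
\end{equation*}
In particular, the Picard numbers of the finite \'etale covers of the moduli stack of genus $3$ curves are unbounded, and so are the second Betti numbers of the finite index subgroups of $\Gamma$.
\end{thm}

\begin{proof}
By Lemma~\ref{countlem}, the space $F^{G_n}$ is the induced representation in the statement and has dimension $36n^{14}$. Since $G_n\cap\I=\tau^{-1}(nU)$, the characters of $U$ occurring in $F^{G_n}$ satisfy $\psi^n=1$. Among these, only the trivial one satisfies $\psi^6=1$. Theorem~\ref{relationthm} therefore gives $R^{G_n}=R_1\cong\phi_{35b}$.
\end{proof}

The index of $G_n$ in $\Gamma$ is $O(n^{35})$. Along this family the Picard number thus grows at least like the $2/5$ power of the degree of the cover.

We stress that these theorems describe only the part of $H^2$ spanned by hyperelliptic divisors. We have not determined the Picard numbers themselves, nor the spaces $R_\psi$ for $\psi$ of order $2$, $3$ or $6$. The argument also says nothing about Picard numbers in higher genus, where the hyperelliptic locus is no longer a divisor.

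\section{Plane quartics}
\label{quarticsec}

Finally we translate the results to the quartic locus, for which we need the following.

\begin{thm}[Putman \cite{putmanab}]
If $G\subset\Gamma$ has finite index and contains $\K$, then $H^1(\M(G))=0$.
\end{thm}

Although more and more divisors are removed from $\M(G)$ to form $\Q(G)$, the first cohomology of the complement stays bounded.

\begin{thm}
If $G\subset\Gamma$ has finite index and contains $\K$, then $H^1(\Q(G))$ has dimension at most $6^{16}$. If $n$ is prime to $6$, then pullback gives an isomorphism
\begin{equation*}
 H^1(\Q(G_n))\cong H^1(\Q[2])=\phi_{35b}.
\end{equation*}
\end{thm}

\begin{proof}
In the Gysin sequence
\begin{equation*}
 H^1(\M(G))\to H^1(\Q(G))\to H^0(\Hy(G))\to H^2(\M(G))
\end{equation*}
the first group vanishes. Hence $H^1(\Q(G))\cong R^G$, compatibly with pullback. We saw above that $\dim R\leq6^{16}$ and that $R^{G_n}=R_1$.
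\end{proof}

\begin{thebibliography}{ACG11}

\bibitem[A'C79]{acampo}
N.~A'Campo, \emph{Tresses, monodromie et le groupe symplectique}, Comment. Math. Helv. \textbf{54} (1979), 318--327.

\bibitem[ACG11]{acg}
E.~Arbarello, M.~Cornalba and P.~A.~Griffiths, \emph{Geometry of algebraic curves, Volume II}, Springer, 2011.

\bibitem[Ber17]{bergvall}
O.~Bergvall, \emph{Equivariant cohomology of moduli spaces of genus three curves with level two structure}, arXiv preprint, 2017.

\bibitem[BH73]{birmanhilden}
J.~S.~Birman and H.~M.~Hilden, \emph{On isotopies of homeomorphisms of Riemann surfaces}, Ann. of Math. (2) \textbf{97} (1973), 424--439.

\bibitem[FM12]{farbmargalit}
B.~Farb and D.~Margalit, \emph{A primer on mapping class groups}, Princeton University Press, 2012.

\bibitem[Gai26]{gaifullin}
A.~A.~Gaifullin, \emph{Finite generation of the second homology group of the genus three Torelli group}, arXiv:2611.20353.

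\bibitem[HS89]{haassusskind}
A.~Haas and P.~Susskind, \emph{The geometry of the hyperelliptic involution in genus two}, Proc. Amer. Math. Soc. \textbf{105} (1989), 159--165.

\bibitem[Hai95]{hain}
R.~Hain, \emph{Torelli groups and geometry of moduli spaces of curves}, Current topics in complex algebraic geometry, MSRI Publ. 28, Cambridge University Press, 1995, 97--143.

\bibitem[HK14]{hubbardkoch}
J.~H.~Hubbard and S.~Koch, \emph{An analytic construction of the Deligne--Mumford compactification of the moduli space of curves}, J. Differential Geom. \textbf{98} (2014), 261--313.

\bibitem[Joh80]{johnson}
D.~Johnson, \emph{An abelian quotient of the mapping class group $\mathcal{I}_g$}, Math. Ann. \textbf{249} (1980), 225--242.

\bibitem[Loo97]{looijenga}
E.~Looijenga, \emph{Prym representations of mapping class groups}, Geom. Dedicata \textbf{64} (1997), 69--83.

\bibitem[Mor93]{morita}
S.~Morita, \emph{The extension of Johnson's homomorphism from the Torelli group to the mapping class group}, Invent. Math. \textbf{111} (1993), 197--224.

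\bibitem[PdJ95]{pikaartdejong}
M.~Pikaart and A.~J.~de~Jong, \emph{Moduli of curves with non-abelian level structure}, The moduli space of curves, Progr. Math. 129, Birkh\"auser, 1995, 483--509.

\bibitem[Put10]{putmanab}
A.~Putman, \emph{A note on the abelianizations of finite-index subgroups of the mapping class group}, Proc. Amer. Math. Soc. \textbf{138} (2010), 753--758.

\bibitem[Put12]{putman}
A.~Putman, \emph{The second rational homology group of the moduli space of curves with level structures}, Adv. Math. \textbf{229} (2012), 1205--1234.

\bibitem[PW13]{putmanwieland}
A.~Putman and B.~Wieland, \emph{Abelian quotients of subgroups of the mapping class group and higher Prym representations}, J. Lond. Math. Soc. (2) \textbf{88} (2013), 79--96.

\end{thebibliography}

\end{document}
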